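\documentclass[11pt, oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsfonts, amsthm, url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pts}{\mathcal P}
\newcommand{\prm}{\mathcal S}
\def\eps{{\varepsilon}}

\newcommand{\parag}[1]{\vspace{2mm}

\noindent{\bf #1} }

\begin{document}

\title{Distinct Distances in $\ell_p$ Spaces of High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\neq 2$ be a rational number with $1<p<\infty$, and let $d\ge 52$.
We prove that every set of $n$ points in $\RR^d$ contains a point that determines $\Omega(n^{2/d+c})$ distinct $\ell_p$ distances, where $c>0$ depends only on $d$.
Thus, the lower bound that Erd\H os conjectured for Euclidean space also holds in these spaces, with a polynomial factor to spare.
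In every dimension we obtain the bound $\Omega(n^{2/(d+1)})$, and more generally $\Omega(n^{2/(k+1)})$ for points on a $k$-dimensional semi-algebraic set of constant complexity.

The proof partitions the points and then partitions their bisectors.
It relies on showing that, when $p\neq 2$, a set of small codimension lies in only a low-dimensional family of bisectors.
\end{abstract}

\section{Introduction}

The \emph{distinct distances problem} can be posed in any normed space: how few values can $\|x-y\|$ take when $x$ and $y$ range over a set of $n$ points?
We study this problem in $\RR^d$ with the $\ell_p$ norm
\[ \|x\|_p = \left(|x_1|^p+\cdots+|x_d|^p\right)^{1/p}. \]

Erd\H os \cite{Erd46} introduced the Euclidean case in 1946.
A cubical piece of $\ZZ^d$ with $n$ points determines $O(n^{2/d})$ Euclidean distances, and Erd\H os conjectured that this is optimal for $d\ge 3$.
For many years the best bounds came from the work of Solymosi and Vu \cite{SV08}, which gives $\Omega(n^{2/d-2/(d(d+2))})$.
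Guth and Katz \cite{GK15} nearly settled the planar problem, and recently Tidor, Yu, and Zakharov \cite{TYZ26} obtained the bound $n^{2/3-o(1)}$ in $\RR^3$.
A subsequent preprint of OpenAI proves the conjecture in every dimension $d\ge 3$.

\begin{theorem}[OpenAI \cite{OAI26}] \label{th:Euclid}
For every fixed $d\ge 3$, every set of $n\ge 2$ points in $\RR^d$ determines $\Omega(n^{2/d})$ distinct Euclidean distances.
\end{theorem}

Much less is known for other norms (see Swanepoel \cite{Swa17} for a survey).
In the plane, Garibaldi \cite{Gar04} proved the bound $\Omega(n^{4/5})$ for $\ell_p$ distances, and AlQady et al.\ \cite{Poly20} improved it to $\Omega(n^{6/7-\eps})$ for integers $p>2$.
MacArthur and Sheffer \cite{MS26} recently considered more general well-behaved norms.
There are also strong results about generic norms.
Alon, Buci\'c, and Sauermann \cite{ABS23} showed that a typical norm on $\RR^d$ forces $(1-o(1))n$ distinct distances.
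Adiprasito and Buci\'c \cite{AB26} showed that, for all but countably many $p$, a single $\ell_p$ distance occurs $O(n\log^2 n)$ times among $n$ points in the plane.

These results do not address a specific space such as $\RR^d$ with the $\ell_3$ or the $\ell_4$ norm.
In particular, they leave open whether Erd\H os's bound $\Omega(n^{2/d})$ holds there.
This bound fails for $p=1$ and for $p=\infty$, where the lattice determines only $O(n^{1/d})$ distances.
For the intermediate values $p\neq 2$, one difficulty is that the arguments of \cite{GK15,TYZ26} take place in the group of rigid motions, while the $\ell_p$ norm has only finitely many linear isometries.

Our main result answers this question for every rational $p$, once the dimension is at least 52.
The bound holds even when all distances are measured from a single point.
For a finite set $\pts\subset \RR^d$, we write
\[ D_p(\pts) = \max_{x\in \pts} \big|\{\|x-y\|_p :\, y\in \pts\}\big|. \]

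\begin{theorem} \label{th:Main}
For every $d\ge 52$ there exists $c>0$ with the following property.
Let $p\neq 2$ be a rational number with $1<p<\infty$.
Then every set $\pts$ of $n$ points in $\RR^d$ satisfies
\[ D_p(\pts) = \Omega\left(n^{2/d+c}\right). \]
When $d$ is larger than some absolute constant, we have $D_p(\pts)=\Omega(n^{2.05/d})$.
\end{theorem}

Together with Theorem \ref{th:Euclid} and the lattice example, this singles out the Euclidean norm.

\begin{corollary}
Let $d\ge 52$ and let $1<p<\infty$ be rational.
The minimum number of distinct $\ell_p$ distances determined by $n$ points in $\RR^d$ is $\Omega(n^{2/d})$.
This minimum is $O(n^{2/d})$ if and only if $p=2$.
\end{corollary}

The proof of Theorem \ref{th:Main} requires a bound for points on lower-dimensional sets.
This bound holds in all dimensions, and also for $p=2$.

\begin{theorem} \label{th:Semi}
Let $1<p<\infty$ be rational, and let $W\subseteq \RR^d$ be a semi-algebraic set of constant complexity and dimension at most $k$.
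Then every set $\pts$ of $n$ points in $W$ satisfies $D_p(\pts)=\Omega(n^{2/(k+1)})$.
\end{theorem}

{\bf Remarks.}
(i) We do not settle the question for $3\le d\le 51$.
In these dimensions our bound is $\Omega(n^{2/(d+1)})$, from Theorem \ref{th:Semi} with $W=\RR^d$.
We also do not handle irrational $p$, since our partitioning tool requires semi-algebraic sets. \\
(ii) We do not claim that the exponent of Theorem \ref{th:Main} is tight.
For an integer $p$, the lattice determines $O(n^{p/d})$ distances. \\
(iii) Sheffer's survey \cite{Sh14} asks for distinct distances bounds for points on varieties in Euclidean space.
For surfaces in $\RR^3$, see Sharir and Solomon \cite{SS16}.
The case $p=2$ of Theorem \ref{th:Semi} gives such a bound for varieties of any dimension $k$, with an exponent that does not depend on $d$.
A lattice in a $k$-flat shows that this exponent cannot be larger than $2/k$. \\
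(iv) Theorem \ref{th:Euclid} is not used in the proofs of Theorems \ref{th:Main} and \ref{th:Semi}.
\vspace{1.5mm}

The proof of Theorem \ref{th:Semi} adapts an argument of Solymosi and Vu \cite{SV08}.
One partitions the points, finds two points of the same part whose bisector is rich, and applies induction on the dimension.
Euclidean bisectors are hyperplanes, so their induction stays in the class of Euclidean spaces.
Our induction passes through curved sets, and we use the convexity of $|t|^p$ to make sure that the dimension drops in each step.

To go beyond the exponent $2/d$, we also partition the parameter space of the bisectors.
Partitioning a parameter space is a standard tool in incidence geometry (for example, see \cite{FPSSZ17}).
Here it produces a group of bisectors that have unusually many points in common.
In Euclidean space this is of no use, since these bisectors may all be the same hyperplane.
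We show that when $p\neq 2$, we can choose bisectors from the group so that each lowers the dimension of the common intersection.
This leads to a set that contains more points than Theorem \ref{th:Semi} allows.

Section \ref{sec:Prelim} collects the facts that we need about semi-algebraic sets and partitions.
In Section \ref{sec:Semi} we prove Theorem \ref{th:Semi}.
In Section \ref{sec:Bisectors} we study how $\ell_p$ bisectors intersect, and this is where the assumption $p\neq 2$ enters.
Finally, in Section \ref{sec:Main} we prove Theorem \ref{th:Main}, with an explicit exponent.

\section{Preliminaries: Semi-algebraic sets} \label{sec:Prelim}

Throughout the paper, the dimension $d$ and the rational number $1<p<\infty$ are fixed.
The constants in the asymptotic notation may depend on $d$, on $p$, and on any other parameter that is declared to be constant.
We set
\[ \varphi(t) = |t|^p \qquad \text{ and } \qquad f(x,y) = \|x-y\|_p^p = \sum_{i=1}^d \varphi(x_i-y_i). \]
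Since $p$ is rational, these functions are semi-algebraic.
The derivative $\varphi'$ is strictly increasing.
Away from the origin $\varphi$ is analytic, and $\varphi''(t) = p(p-1)|t|^{p-2}>0$.

\parag{Complexity and dimension.}
A set in $\RR^m$ is \emph{semi-algebraic} if membership in it is determined by the signs of finitely many polynomials.
Its \emph{complexity} is the smallest possible sum of the degrees of these polynomials.
We rely on the following standard facts, which can be found in \cite{BPR06,BCR98}.

A set that is defined from constant-complexity sets by a first-order formula of constant length is also of constant complexity.
A discrete set of constant complexity has $O(1)$ points.
Injective semi-algebraic maps preserve dimension.
If $Z\subseteq \RR^{m}\times \RR^{m'}$ is of constant complexity, then the set of points $y\in \RR^m$ whose fiber $Z_y$ has dimension $i\ge 0$ is of constant complexity and of dimension at most $\dim Z-i$.

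A \emph{patch} of dimension $k$ is a set $\psi(U)$, where $U\subseteq \RR^k$ is open, connected, and semi-algebraic, and $\psi$ is an injective analytic semi-algebraic map whose inverse is a projection on $k$ of the coordinates.
Every constant-complexity set is a disjoint union of $O(1)$ patches of constant complexity.

\parag{Partitions.}
We say that a set $Z$ \emph{crosses} a finite set $G$ if $Z$ contains some, but not all, of the points of $G$.
The following is the 1-uniform case of a regularity lemma of Tidor and Yu, which is proved by multilevel polynomial partitioning.

\begin{theorem}[Tidor and Yu {\cite[Theorem 1.3]{TY24}}] \label{th:TY}
Let $Q\subset \RR^k$ be finite, let $E\ge 1$, and let $\eps>0$.
Then $Q$ can be partitioned into $O_k((E/\eps)^k)$ subsets, such that for every semi-algebraic set $Z$ of complexity at most $E$, the subsets crossed by $Z$ have total size at most $\eps|Q|$.
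\end{theorem}

In our applications $E$ is a constant that is fixed in advance.
We require a variant in which the subsets have comparable sizes.

\begin{lemma} \label{le:Partition}
Let $Q\subset \RR^k$ be finite and nonempty, and let $A\ge 1$.
Then there exist $O(A^k)$ disjoint subsets of $Q$, called \emph{parts}, that cover at least half of $Q$ and satisfy the following. \\
(a) Every part has size $\Omega(|Q|/A^k)$ and at most $\lceil |Q|/A^k\rceil$. \\
(b) For every constant-complexity set $Z$, the parts crossed by $Z$ have total size at most $|Q|/A$.
In particular, $Z$ crosses $O(A^{k-1})$ parts.
\end{lemma}
\begin{proof}
We apply Theorem \ref{th:TY} with $\eps=1/A$.
We then cut each subset into pieces of size $\lceil |Q|/A^k\rceil$ and at most one smaller piece.
The number of pieces is $M=O(A^k)$.
A piece that is crossed by $Z$ is contained in a subset that is crossed by $Z$.
The parts are the pieces of size at least $|Q|/(2M)$, and the other pieces cover at most half of $Q$.
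\end{proof}

Given such parts, an ordered pair $(y,y')\in Q^2$ is \emph{close} if $y$ and $y'$ belong to the same part.
We allow $y=y'$.

\begin{lemma} \label{le:Close}
Let $Q$ be a set of $n$ points in $\RR^k$, let $1\le A\le \min\{D,n^{1/k}\}$, and consider the parts from Lemma \ref{le:Partition}. \\
(a) The number of close pairs is $O(n^2/A^k)$. \\
(b) Let $Z_1,\ldots,Z_m$ be disjoint constant-complexity sets that cover $Q$, where $m\le D$.
Let $Q'$ be a set of at least $n/4$ points from the union of the parts.
Then $\Omega(n^2/(DA^{k-1}))$ close pairs have both of their points in $Q'$ and in the same set $Z_i$.
\end{lemma}
\begin{proof}
(a) Every point is close to at most $\lceil n/A^k\rceil \le 2n/A^k$ points.

(b) A \emph{class} is a nonempty intersection of a part with a set $Z_i$.
If a part intersects more than one of the sets $Z_i$, then it is crossed by every $Z_i$ that it intersects.
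The number of classes is thus $O(A^k+DA^{k-1})=O(DA^{k-1})$.
By the Cauchy--Schwarz inequality, the number of ordered pairs from $Q'$ that lie in a common class is at least $|Q'|^2$ divided by the number of classes.
\end{proof}

\section{Distinct distances on semi-algebraic sets} \label{sec:Semi}

In this section we prove Theorem \ref{th:Semi}.
The main issue is that a bisector of two points of $W$ might contain an open subset of $W$.
We first show that, on a suitable patch, few pairs of points behave in this way.

We say that a $k$-dimensional patch $\psi(U)\subseteq \RR^d$ is \emph{sign-regular} if every $k\times k$ minor of the Jacobian matrix of $\psi$ has a constant sign on $U$ (positive, negative, or zero).
For such a patch, let $I$ be the set of indices $i$ for which the coordinate $\psi_i$ is not constant.
For $u,v\in U$, we set
\[ F(u,v) = f(\psi(u),\psi(v)) = \sum_{i\in I}\varphi(\psi_i(u)-\psi_i(v)) \]
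and
\[ U_u = \{v\in U :\, \psi_i(v)\neq \psi_i(u) \text{ for every } i\in I\}. \]
Since $U$ is connected and $\psi$ is analytic, the set $U\setminus U_u$ has an empty interior, so its dimension is smaller than $k$.
When $v\in U_u$, the function $F$ is analytic near $(u,v)$.
We may thus define $g_u: U_u\to \RR^k$ by $g_u(v) = \nabla_u F(u,v)$.

\begin{lemma} \label{le:Gradient}
Let $\psi(U)$ be a sign-regular patch of constant complexity and dimension $k\ge 1$.
For every $u\in U$, every fiber of $g_u$ consists of $O(1)$ points.
\end{lemma}
\begin{proof}
Let $J$ be the $|I|\times k$ Jacobian matrix of $(\psi_i)_{i\in I}$.
For $S\subseteq I$ of size $k$, let $J_S$ be the submatrix formed by the rows of $S$.
The Jacobian matrix of $g_u$ at $v$ is $-J(u)^T H J(v)$, where $H$ is the diagonal matrix with the positive entries $h_i=\varphi''(\psi_i(u)-\psi_i(v))$.
By the Cauchy--Binet formula,
\[ \det\left(J(u)^T H J(v)\right) = \sum_{S\subseteq I,\ |S|=k} \det J_S(u)\cdot \det J_S(v) \cdot \prod_{i\in S} h_i. \]
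Since the patch is sign-regular, every term of this sum is non-negative.
When $S$ is the set of coordinates on which $\psi^{-1}$ projects, $J_S$ is the identity matrix and the corresponding term is positive.
Thus, $g_u$ is a local diffeomorphism.
Its fibers are discrete sets of constant complexity, so each has $O(1)$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Semi}.]
We prove by induction on $k$ that $D_p(\pts)\le D$ implies $n=O(D^{(k+1)/2})$.
Note that the assumption $D_p(\pts)\le D$ is inherited by subsets of $\pts$.
When $k=0$, the set $W$ has $O(1)$ points.

Assume that $k\ge 1$.
We decompose $W$ into $O(1)$ patches.
For every $k$-dimensional patch $\psi(U)$, we split $U$ according to the signs of the $k\times k$ minors of the Jacobian matrix, and decompose each resulting set into patches.
This expresses $W$ as a union of $O(1)$ sign-regular patches of dimension $k$ and a constant-complexity set of a smaller dimension.
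The induction hypothesis handles the latter set.
We may thus assume that $W=\psi(U)$ is a sign-regular patch.
We may also assume that $n\ge CD^{(k+1)/2}$ for a sufficiently large constant $C$, since otherwise we are done.

Set $Q=\psi^{-1}(\pts)\subset \RR^k$, and apply Lemma \ref{le:Partition} to $Q$ with $A=\sqrt{D}$.
Note that $A\le \min\{D,n^{1/k}\}$.
Consider a point $u\in Q$.
By applying the induction hypothesis to $\psi(U\setminus U_u)$, we get that $O(D^{k/2})$ points of $Q$ are not in $U_u$.
Thus, at least $n/4$ points of $Q\cap U_u$ belong to parts.
The set $Q$ is covered by at most $D$ level sets of $F(u,\cdot)$.
By Lemma \ref{le:Close}(b), there are $\Omega(n^2/D^{(k+1)/2})$ close pairs $(v,v')$ with $v,v'\in U_u$ and $F(u,v)=F(u,v')$.
By Lemma \ref{le:Gradient}, only $O(n)$ of these pairs satisfy $g_u(v)=g_u(v')$.
Since $C$ is large, $\Omega(n^2/D^{(k+1)/2})$ close pairs satisfy
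\begin{equation} \label{eq:Transversal}
v,v'\in U_u, \qquad F(u,v)=F(u,v'), \qquad \text{ and } \qquad g_u(v)\neq g_u(v').
\end{equation}

We sum this over the $n$ choices of $u$.
By Lemma \ref{le:Close}(a), there are $O(n^2/D^{k/2})$ close pairs.
Hence, some close pair $(v,v')$ satisfies \eqref{eq:Transversal} with $\Omega(n/\sqrt{D})$ points $u\in Q$.
Fix this pair, and let $U'$ be the set of all points $u\in U$ that satisfy \eqref{eq:Transversal}.
Then $U'$ is of constant complexity.
Near each point of $U'$, the function $F(\cdot,v)-F(\cdot,v')$ is analytic, has a nonzero gradient, and vanishes on $U'$.
This implies that $\dim U'\le k-1$.
Applying the induction hypothesis to $\psi(U')$ gives $n/\sqrt{D}=O(D^{k/2})$, as required.
\end{proof}

We also need a version of this bound for pairs of points.

\begin{corollary} \label{co:Pairs}
Let $\pts\subset \RR^d$ satisfy $D_p(\pts)\le D$, and let $Z\subseteq \RR^d\times \RR^d$ be a set of constant complexity and dimension at most $e$.
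Then $|Z\cap \pts^2| = O(D^{e/2+1})$.
\end{corollary}
\begin{proof}
For $0\le i\le \min\{d,e\}$, the set of points $y$ with $\dim Z_y=i$ has dimension at most $e-i$.
By Theorem \ref{th:Semi}, this set contains $O(D^{(e-i+1)/2})$ points $y\in \pts$, and each of the corresponding fibers contains $O(D^{(i+1)/2})$ points of $\pts$.
It remains to multiply these two bounds and to sum over $i$.
\end{proof}

\section{The structure of $\ell_p$ bisectors} \label{sec:Bisectors}

The \emph{support} of a pair of distinct points $y,y'\in \RR^d$ is the set $T=\{i :\, y_i\neq y'_i\}$.
The coordinates outside of $T$ cancel in $f(x,y)-f(x,y')$, so we do not include them when parameterizing bisectors.
For a nonempty set $T\subseteq \{1,\ldots,d\}$ of size $q$, we define
\[ \Lambda_T = \left\{(a,b)\in \RR^T\times \RR^T :\, a_i\neq b_i \text{ for every } i\in T\right\} \subset \RR^{2q}. \]
The \emph{bisector} of $\theta=(a,b)\in \Lambda_T$ is
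\[ B(\theta) = \Big\{x\in \RR^d :\, \sum_{i\in T}\big(\varphi(x_i-a_i)-\varphi(x_i-b_i)\big)=0\Big\}. \]
The \emph{parameter} of a pair $(y,y')$ with support $T$ is $\theta=((y_i)_{i\in T},(y'_i)_{i\in T})$.
A point $x$ satisfies $\|x-y\|_p=\|x-y'\|_p$ if and only if $x\in B(\theta)$.

Since $\varphi'$ is strictly increasing, every term in the definition of $B(\theta)$ is a strictly monotone function of $x_i$.
Thus, for $i\in T$, a line parallel to the $i$'th axis meets $B(\theta)$ at most once.
This implies that $\dim B(\theta)\le d-1$.

\subsection{Bisectors that contain a given set}

For a nonempty semi-algebraic set $Y\subseteq \RR^d$, we consider the bisectors that fail to reduce its dimension:
\[ \Lambda_T(Y) = \{\theta\in \Lambda_T :\, \dim (B(\theta)\cap Y)=\dim Y\}. \]
This set is semi-algebraic, and it is of constant complexity when $Y$ is.
The following lemma is false for $p=2$, since a hyperplane is the Euclidean bisector of a $d$-dimensional family of pairs.

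\begin{lemma} \label{le:FewBisectors}
Assume that $p\neq 2$, and let $Y\subseteq \RR^d$ be a semi-algebraic set of dimension $d-r\ge 1$.
Then $\dim \Lambda_T(Y)\le 2r$.
\end{lemma}
\begin{proof}
We may assume that $\Lambda_T(Y)$ is not empty, and we denote its dimension as $e$.
We first replace $Y$ with a set that is fully contained in the bisectors.
Decompose $Y$ into patches.
For every $\theta\in \Lambda_T(Y)$, there exist a patch $\psi(U)$ of dimension $d-r$ and an open ball $U'\subseteq U$ with a rational center and radius, such that $\psi(U')\subseteq B(\theta)$.
There are countably many such sets $\psi(U')$.
By considering the $e$-dimensional Hausdorff measure, we note that $\Lambda_T(Y)$ cannot be covered by countably many semi-algebraic sets of dimension smaller than $e$.
Thus, there exists $M=\psi(U')$ for which the semi-algebraic set
\[ \Sigma = \{\theta\in \Lambda_T :\, M\subseteq B(\theta)\} \]
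has dimension $e$.
Note that $M$ is a connected analytic manifold of dimension $d-r$.
Fix a point $\theta^*=(a^*,b^*)\in \Sigma$ such that every ball around $\theta^*$ intersects $\Sigma$ in a set of dimension $e$.

Let $K$ be the set of indices $i\in T$ for which the $i$'th coordinate is constant on $M$, and set $T'=T\setminus K$.
For $i\in T'$, consider the function
\[ s_i(t) = \frac{|t-a^*_i|}{|t-b^*_i|}. \]
Since $a^*_i\neq b^*_i$, this function takes every value at most twice.
For $i\in T'$, every level set of the $i$'th coordinate is nowhere dense in $M$.
We can thus choose $x\in M$ and then $z\in M$, such that every $i\in T'$ satisfies
\begin{equation} \label{eq:TwoPoints}
x_i,z_i\notin \{a^*_i,b^*_i\} \qquad \text{ and } \qquad s_i(x_i)\neq s_i(z_i).
\end{equation}

For $\theta=(a,b)$ and $w\in \{x,z\}$, we set
\[ \gamma_w(\theta) = \big(\varphi'(w_i-a_i)-\varphi'(w_i-b_i)\big)_{i\in T'} \in \RR^{T'}. \]
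We think of $\RR^{T'}$ and $\RR^K$ as coordinate subspaces of $\RR^d$.
Let $N_w$ be the $r$-dimensional linear space that is normal to $M$ at $w$.
When $\theta\in \Sigma$, the function $y\mapsto \sum_{i\in T'}(\varphi(y_i-a_i)-\varphi(y_i-b_i))$ is constant on $M$, because the terms with $i\in K$ are constant there.
The gradient of this function at $w$ is $\gamma_w(\theta)$, so $\gamma_w(\theta)\in N_w\cap \RR^{T'}$.
Since $N_w$ also contains $\RR^K$, we have that $\dim (N_w\cap \RR^{T'})\le r-|K|$.

Define $\Gamma:\Lambda_T\to \RR^{2q}$ as
\[ \Gamma(\theta) = \big((a_i,b_i)_{i\in K},\ \gamma_x(\theta),\ \gamma_z(\theta)\big). \]
By the preceding paragraph, $\Gamma(\Sigma)$ is contained in a linear space of dimension at most $2|K|+2(r-|K|)=2r$.

By \eqref{eq:TwoPoints}, the map $\Gamma$ is analytic near $\theta^*$.
After reordering coordinates, its Jacobian matrix at $\theta^*$ is block diagonal, with one $2\times 2$ block for each $i\in T$.
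For $i\in K$ this block is the identity.
For $i\in T'$ it is
\[ \begin{pmatrix} -\varphi''(x_i-a^*_i) & \varphi''(x_i-b^*_i) \\ -\varphi''(z_i-a^*_i) & \varphi''(z_i-b^*_i) \end{pmatrix}. \]
This block is singular if and only if $s_i(x_i)^{p-2}=s_i(z_i)^{p-2}$.
Since $p\neq 2$, this is ruled out by \eqref{eq:TwoPoints}.
Thus, the semi-algebraic map $\Gamma$ is injective on a ball around $\theta^*$.
Since $\Sigma$ has dimension $e$ in this ball, we conclude that $e\le 2r$.
\end{proof}

\subsection{Intersecting rich bisectors}

If $j$ bisectors each contain a $\rho$-fraction of a point set, then one might expect their intersection to contain a $\rho^j$-fraction.
The following lemma does better, by choosing all of the bisectors from one part of a partition of $\Lambda_T$.

\begin{lemma} \label{le:Greedy}
There exists a constant $c_0>0$ that satisfies the following.
Let $\pts$ be a set of $n$ points in $\RR^d$, let $|T|=q$, and let $\prm\subset \Lambda_T$ be finite and nonempty.
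Assume that $|B(\theta)\cap \pts|\ge \rho n$ for every $\theta\in \prm$, where $0<\rho\le 1$.
Let $1\le A\le 1/\rho$ and $1\le j\le d$.
Assume that every set $Y$ that is an intersection of fewer than $j$ bisectors and has dimension larger than $d-j$ satisfies
\begin{equation} \label{eq:NonDeg}
|\prm\cap \Lambda_T(Y)| \le c_0\cdot \frac{\rho |\prm|}{A^{2q-1}}.
\end{equation}
Then there exists an intersection of at most $j$ bisectors that has dimension at most $d-j$ and contains $\Omega\left(\rho n (\rho A)^{j-1}\right)$ points of $\pts$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{le:Partition} to $\prm\subset \RR^{2q}$ with the parameter $A$.
For $x\in \pts$, the set $Z_x=\{\theta\in \Lambda_T :\, x\in B(\theta)\}$ is of constant complexity.
Set $\eta=\rho A/4$, and note that $\eta<1$.
We say that $x$ is \emph{heavy} for a part $G$ if $|G\cap Z_x|\ge \eta|G|$.

There are at least $\rho n|\prm|/2$ pairs $(x,\theta)$ such that $\theta$ belongs to a part and $x\in B(\theta)\cap \pts$.
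If $x$ is not heavy for the part of $\theta$, then $Z_x$ crosses this part.
By Lemma \ref{le:Partition}(b), the number of pairs of this kind is at most
\[ n\cdot \eta\cdot \frac{|\prm|}{A} = \frac{\rho n|\prm|}{4}. \]
Thus, there exist a part $G$ and $\theta_1\in G$ such that $Y_1=B(\theta_1)$ contains a set $X_1\subseteq \pts$ of at least $\rho n/4$ points that are heavy for $G$.
By Lemma \ref{le:Partition}(a), we have $\eta|G|=\Omega(\rho|\prm|/A^{2q-1})$.
We choose $c_0$ so that the right side of \eqref{eq:NonDeg} is at most $\eta|G|/2$.

Assume that we have an intersection $Y_i$ of $i$ bisectors with $\dim Y_i\le d-i$, and a set $X_i\subseteq X_1\cap Y_i$ with $|X_i|\ge (\eta/2)^{i-1}|X_1|$.
This holds for $i=1$.
If $\dim Y_i\le d-j$, then we stop.
Otherwise $i<j$, and \eqref{eq:NonDeg} applies to $Y_i$.
Every point of $X_i$ is heavy for $G$, so it lies in $B(\theta)$ for at least $\eta|G|/2$ parameters $\theta\in G\setminus \Lambda_T(Y_i)$.
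By averaging, there exists $\theta_{i+1}\in G\setminus \Lambda_T(Y_i)$ whose bisector contains at least $\eta|X_i|/2$ points of $X_i$.
We set
\[ Y_{i+1}=Y_i\cap B(\theta_{i+1}) \qquad \text{ and } \qquad X_{i+1}=X_i\cap B(\theta_{i+1}). \]
Since $\theta_{i+1}\notin \Lambda_T(Y_i)$, we have that $\dim Y_{i+1}<\dim Y_i$.

The process stops at some $i\le j$.
Then $Y_i$ contains at least $(\eta/2)^{j-1}\rho n/4$ points of $\pts$.
\end{proof}

\section{Distinct distances in $\ell_p^d$} \label{sec:Main}

We now combine the results of the two preceding sections.
The following is an explicit form of Theorem \ref{th:Main}.

\begin{theorem} \label{th:Explicit}
Let $p\neq 2$ be a rational number with $1<p<\infty$, and let $d$ and $j$ be positive integers such that
\[ \Delta = \frac{(d-1)(j-3)-j(4j+1)}{4(d-1+2j)} \]
is positive.
For every constant $\eps>0$, every finite set $\pts\subset \RR^d$ with $D_p(\pts)\le D$ satisfies $|\pts| = O\left(D^{d/2-\Delta+\eps}\right)$.
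\end{theorem}
\begin{proof}
We begin with a rough description of the argument, for a set of about $D^{d/2}$ points and a large $d$.
The bisectors of close pairs contain about a $D^{-1/2}$-fraction of the points.
Lemma \ref{le:FewBisectors} lets us apply Lemma \ref{le:Greedy} to these bisectors with $A=D^{1/4}$.
Then every bisector after the first lowers the dimension while losing a factor of only about $D^{1/4}$ in the number of points.
On the other hand, the bound of Theorem \ref{th:Semi} shrinks by a factor of $D^{1/2}$ with each dimension.
After several steps we reach a contradiction.

\parag{Parameters.}
We set
\[ \tau = \frac12+\frac{2\Delta+j+1/4}{d-1} \qquad \text{ and } \qquad \mu = \Delta+j-\frac14+\eps. \]
The definition of $\Delta$ is equivalent to
\begin{equation} \label{eq:Tau}
j\left(\frac34-\tau\right) = \Delta+\frac34.
\end{equation}
Since $\Delta>0$, we get that $1/2<\tau<3/4$.
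In particular, $j<d$.

Increasing $D$ preserves the assumption $D_p(\pts)\le D$, so we may assume that $D$ is larger than any given constant.
It then suffices to show that $|\pts|<n$, where $n=\lceil D^{d/2-\Delta+\eps}\rceil$.
Assume for contradiction that this is false.
After removing points, we have that $|\pts|=n$.
Note that $\log n=O(\log D)$.

Set $A_1=D^{1-\tau}$.
Since $(1-\tau)(d-1)=d/2-2\Delta-j-3/4$, we have
\begin{equation} \label{eq:A1}
D^{d/2-\Delta+\eps} = D^{1+\mu}A_1^{d-1}.
\end{equation}
We also have $1\le A_1\le D$, so \eqref{eq:A1} implies that $A_1^d\le n$.

\parag{Finding many rich bisectors.}
We apply Lemma \ref{le:Partition} to $\pts$ with the parameter $A_1$.
By Lemma \ref{le:Close}(a) and \eqref{eq:A1}, the number of close pairs is
\begin{equation} \label{eq:ClosePairs}
O\left(n^2/A_1^d\right) = O\left(nD^{\mu+\tau}\right).
\end{equation}
For every $x\in \pts$, the set $\pts$ is covered by at most $D$ level sets of $f(x,\cdot)$.
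By Lemma \ref{le:Close}(b) and \eqref{eq:A1}, there are $\Omega(nD^{\mu})$ close pairs $(y,y')$ with $f(x,y)=f(x,y')$.
At most $n$ of these have $y=y'$, and this is negligible since $\mu>0$.

For $\theta\in \Lambda_T$, let $m(\theta)$ be the number of close pairs with support $T$ and parameter $\theta$.
Summing the above over $x\in \pts$ gives
\[ \sum_{T\neq \emptyset}\ \sum_{\theta\in \Lambda_T} m(\theta)\cdot |B(\theta)\cap \pts| = \Omega\left(n^2D^{\mu}\right). \]
There are $O(1)$ choices for $T$.
In every nonzero term, $1\le m(\theta)\le n^2$ and $1\le |B(\theta)\cap \pts|\le n$.
By dyadic pigeonholing, there exist a support $T$, a finite set $\prm\subset \Lambda_T$, and numbers $m\ge 1$ and $0<\rho\le 1$ with the following properties.
Every $\theta\in \prm$ satisfies $m\le m(\theta)<2m$ and $\rho n\le |B(\theta)\cap \pts|<2\rho n$, and
\begin{equation} \label{eq:Mass}
m\rho|\prm| = \Omega\left(\frac{nD^{\mu}}{\log^2 D}\right).
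\end{equation}
By \eqref{eq:ClosePairs}, we have that $m|\prm|=O(nD^{\mu+\tau})$.
Combining this with \eqref{eq:Mass} leads to
\begin{equation} \label{eq:Rho}
\rho = \Omega\left(\frac{D^{-\tau}}{\log^2 D}\right).
\end{equation}

\parag{Few bisectors fail to reduce the dimension.}
Set $q=|T|$ and $A_2=\min\{D^{1/4},1/\rho\}$.
We verify \eqref{eq:NonDeg} with $A=A_2$.
Let $Y$ be an intersection of fewer than $j$ bisectors, of dimension larger than $d-j$.
Then $Y$ is of constant complexity, and Lemma \ref{le:FewBisectors} gives $\dim \Lambda_T(Y)\le 2j-2$.

Let $Z$ be the set of pairs in $\RR^d\times \RR^d$ that have support $T$ and a parameter in $\Lambda_T(Y)$.
Such a pair is determined by its parameter and by the $d-q$ coordinates that its two points share.
Thus, $Z$ is a constant-complexity set of dimension at most $d-q+2j-2$.
Every element of $\prm\cap \Lambda_T(Y)$ is the parameter of at least $m$ pairs of $Z\cap \pts^2$.
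By Corollary \ref{co:Pairs},
\[ m\cdot |\prm\cap \Lambda_T(Y)| = O\left(D^{(d-q)/2+j}\right). \]
On the other hand, \eqref{eq:Mass} and $A_2\le D^{1/4}$ imply that
\[ m\cdot \frac{\rho|\prm|}{A_2^{2q-1}} = \Omega\left(\frac{D^{(d/2-\Delta+\eps)+\mu-(2q-1)/4}}{\log^2 D}\right) = \Omega\left(\frac{D^{(d-q)/2+j+2\eps}}{\log^2 D}\right). \]
Since $D$ is large, comparing these two bounds gives \eqref{eq:NonDeg}.

\parag{A set with too many points.}
By Lemma \ref{le:Greedy}, there exists a constant-complexity set $W$ of dimension at most $d-j$ that contains $\Omega(\rho n(\rho A_2)^{j-1})$ points of $\pts$.
From \eqref{eq:Rho} and $\tau>1/4$, we obtain
\[ \rho A_2 = \min\{\rho D^{1/4},1\} = \Omega\left(\frac{D^{1/4-\tau}}{\log^2 D}\right). \]
Thus, $|W\cap \pts|=\Omega(D^{\beta}/\log^{2j} D)$, where
\[ \beta = \frac d2-\Delta+\eps-j\tau+\frac{j-1}{4}. \]
By \eqref{eq:Tau} we have $j\tau=3j/4-\Delta-3/4$, so $\beta=(d-j+1)/2+\eps$.
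However, Theorem \ref{th:Semi} implies that $|W\cap \pts|=O(D^{(d-j+1)/2})$.
For a sufficiently large $D$ this is a contradiction, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Main}.]
By Theorem \ref{th:Explicit}, whenever $\Delta>0$ every set $\pts$ of $n$ points satisfies
\[ D_p(\pts) = \Omega\left(n^{2/(d-2\Delta+2\eps)}\right). \]
For $j=6$ we have
\[ \Delta = \frac{3(d-51)}{4(d+11)}, \]
which is positive when $d\ge 52$.
Taking $\eps=\Delta/2$ gives the first claim, with $c=2/(d-\Delta)-2/d$.

For $j=\lfloor d/8\rfloor$, the ratio $\Delta/d$ tends to $1/80$ as $d$ grows.
Taking $\eps=1$, the above exponent becomes $(80/39-o(1))/d$, where the $o(1)$ term depends only on $d$.
The second claim follows since $80/39>2.05$.
\end{proof}

\end{document}
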